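\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Cbar}{\overline{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\ssm}{\smallsetminus}

\begin{document}
\title[Runge's method and atypical intersections]{Runge's method and atypical intersections in orthogonal Shimura varieties}
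\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Zilber-Pink Conjecture for Hodge generic curves over number fields in orthogonal Shimura varieties of any dimension, assuming only that the curve is not complete. In particular, in a degenerating one-parameter family of K3 surfaces without generic endomorphisms, the Picard number jumps by two or more only finitely often. The required lower bound for Galois orbits comes from Runge's method, applied on a congruence cover whose level depends on the point.
\medskip

Nous d\'emontrons la conjecture de Zilber-Pink pour les courbes Hodge g\'en\'eriques non compl\`etes, d\'efinies sur un corps de nombres, dans les vari\'et\'es de Shimura orthogonales de dimension quelconque. La minoration des orbites galoisiennes provient de la m\'ethode de Runge.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

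Our aim is to prove the Zilber-Pink Conjecture (ZP) for curves that reach the boundary of an orthogonal Shimura variety. Habegger and Pila \cite{HP} showed how point counting reduces problems of this kind to functional transcendence and to a ``Large Galois Orbit'' hypothesis (LGO). The first is now available in every Shimura variety \cite{MPT}, and LGO is the main obstacle that remains. We will verify it by an argument of Runge's type. Throughout, curves are geometrically irreducible.

Let $L$ be a quadratic lattice of signature $(n,2)$. Let $X$ be an associated connected Shimura variety, that is, the quotient of the period domain of $L$ by a congruence subgroup. It has dimension $n$ and is defined over $\Qbar$. We write $X^{[r]}$ for the union of its special subvarieties of codimension at least $r$. We assume $n\ge 3$, since otherwise ZP for curves is a case of the Andr\'e-Oort Conjecture.

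\begin{theorem}\label{thm:main}
Let $V\subseteq X$ be a closed curve, defined over $\Qbar$, that lies in no proper special subvariety. If $V$ is not complete, then $V\cap X^{[2]}$ is finite.
\end{theorem}

This is Pink's Conjecture \cite{Pink} for $V$. All special subvarieties are allowed, and there is no condition on the boundary stratum that $V$ meets. Here is a geometric form of the result.

\begin{corollary}\label{cor:K3}
Consider a smooth projective family of K3 surfaces over a smooth curve, all defined over $\Qbar$, with infinite local monodromy at some puncture. Suppose that the very general fibre has Picard number $\rho\le 17$ and that its transcendental lattice has only scalar Hodge endomorphisms. Then all but finitely many fibres have Picard number at most $\rho+1$ and have neither real nor complex multiplication.
\end{corollary}

Let us recall the closest earlier work. The Siegel threefold $\cA_2$ is an example with $n=3$. There Daw and Orr \cite{DO1,DO2,DO3} proved ZP for curves meeting the $0$-dimensional stratum of the Baily-Borel boundary, using Andr\'e's method of $G$-functions \cite{AndreG}. Their hypothesis was removed in a recent series of preprints, see \cite{OAI2}. Papas \cite{Papas3} adapted that approach to curves in $Y(1)^3$, and a proof of ZP for abelian varieties is given in \cite{OAI1}. Papas \cite{PapasT} and Urbanik \cite{Urbanik} have used $G$-functions to bound heights in other degenerating families, under conditions on the degeneration and on the special points. For $n\ge 4$ we know of no earlier result that covers all non-complete curves.

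The arithmetic content of Theorem \ref{thm:main} is the following instance of LGO. The lattice $\NS(s)$ of Hodge classes at $s$ and the complexity $\Delta(s)$ are defined in Section \ref{sec:special}. We say that $V$ has a point of type III if the logarithm of some local monodromy on $L$ has non-zero square.

\begin{theorem}\label{thm:LGO}
Let $V$ be as in Theorem \ref{thm:main}, defined over a number field $K$, and let $h$ be a Weil height on $V$. There are $c,\kappa>0$ with the following properties.
\begin{enumerate}
\item[(i)] If $s\in V\cap X^{[2]}$, then $h(s)$ and $\Delta(s)$ are at most $c[K(s):K]^\kappa$.
\item[(ii)] If $V$ has a point of type III and $s\in V\cap X^{[1]}$, then $h(s)$ and the discriminant of $\NS(s)$ are at most $c[K(s):K]^\kappa$.
\end{enumerate}
\end{theorem}

Both parts come from Theorem \ref{thm:height}, a height bound for Hodge tensors on degenerating abelian schemes. We explain the idea when $s$ has degree $D$ and carries two independent Hodge classes $\xi_1,\xi_2$.

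The logarithm of the local monodromy at a boundary point has the form $e\wedge w$. Each path from $s$ to that point therefore gives an integer
\[
(\xi_1,e)(\xi_2,w)-(\xi_1,w)(\xi_2,e).
\]
Modulo $m$, this integer depends only on a cusp of the cover of level $m$. If the height of $s$ exceeds a fixed power of $m$, then Runge's method shows that a lift of $s$ is close to \emph{every} cusp, each at some place. A finite place can only serve cusps where our integer is $0$ modulo $m$. The infinite places produce $O(D)$ integers altogether. We take a small prime $\ell$ dividing none of the non-zero ones, and a second small prime $\ell'$. Then we find a cusp of level $\ell\ell'$ where the integer is divisible by $\ell$ but not by $\ell'$. No place is left for this cusp, so the height is small.

Unlike the method of $G$-functions, this argument needs no algebraic relation between periods at the infinite places. Several of its ingredients are borrowed. Runge's method on a general curve goes back to Bombieri \cite{Bombieri}, and Bilu and Parent \cite{BP} combined it with isogeny estimates on modular curves. Lifting exceptional points to congruence covers is central in \cite{CT,EHK}, where the degree of the points is bounded. The use of toric reduction at the finite places follows Andr\'e \cite{AndreG} and Daw and Orr \cite{DO3}.

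We fall short of ZP for all curves in $X$, as the method says nothing about complete curves. Nor do we treat subvarieties of higher dimension or settle LGO for $Y(1)^n$.

Heights are absolute and logarithmic, and $\Qbar\subseteq\CC$. ``Definable'' refers to the structure $\RR_{\rm an,exp}$. The letters $c$ and $\kappa$ denote positive constants that depend only on the fixed data; they may change from one occurrence to the next.

\section{Special subvarieties}\label{sec:special}

\subsection{The orthogonal setting}
Write $(\cdot,\cdot)$ for the bilinear form on $L$ and put $q(x)=(x,x)$. We identify $\bigwedge^2L_\QQ$ with the space of skew-adjoint endomorphisms of $L_\QQ$ by
\[
(e\wedge w)(x)=(w,x)e-(e,x)w.
\]
Let $\check\cD$ be the quadric of isotropic lines in $L_\CC$. The period domain $\cD$ is a connected component of $\{z\in\check\cD;\ (z,\overline z)<0\}$. A point $z\in\cD$ defines a Hodge structure of weight $0$ on $L$ with $L^{1,-1}=z$.

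Suppose $z$ lies above $s\in X$. We put $\NS(s)=L\cap z^\perp$. Let $T\subseteq L_\QQ$ be the orthogonal complement of $\NS(s)$ and let $E$ be the algebra of Hodge endomorphisms of $T$.

\begin{theorem}[Zarhin \cite{Zarhin}]\label{thm:zarhin}
The algebra $E$ is a totally real field or a CM field, on which taking adjoints induces complex conjugation. The Hodge group of $T$ is the special orthogonal group of $T$ over $E$ in the first case, and the unitary group of $T$ over $E$ in the second.
\end{theorem}

In the totally real case $\dim_ET\ge3$, see \cite{vG}. The smallest special subvariety through $s$ has dimension $\dim_ET-2$ in the first case and $\dim_ET-1$ in the second. Since $n\ge3$ we find
\begin{equation}\label{eq:codim2}
s\in X^{[2]}\quad\Longleftrightarrow\quad \operatorname{rank}\NS(s)\ge2\ \text{ or }\ E\ne\QQ.
\end{equation}
At the remaining points of $X^{[1]}$, the lattice $\NS(s)$ has rank $1$.

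Our theorems are not affected by shrinking the congruence subgroup. So we may assume that $X$ is a component of a Shimura variety of neat level for $G=\mathrm{GSpin}(L_\QQ)$. It then carries the Kuga-Satake abelian scheme $\cA\to X$, which is polarised and defined over a number field $K$; see \cite{MP}. The first homology of $\cA$ is the Clifford algebra $H$ of $L$, on which $G$ acts by left multiplication.

Left multiplication also embeds the Clifford algebra, which is $\bigoplus_k\bigwedge^kL_\QQ$ under conjugation, as a subrepresentation of $\End(H_\QQ)$. We fix $G$-equivariant maps
\[
p_k:\End(H)\to{\textstyle\bigwedge^k}L
\]
that are non-zero multiples of projections onto these summands. The Lie algebra of $\Spin(L)$ is the summand with $k=2$.

A point of $\cD$ gives Hodge norms $\|\cdot\|$ on all tensor constructions from $L$ and $\End(H)$. As $\cD$ is homogeneous, the norm of a $G$-equivariant multilinear map between such constructions does not depend on the point.

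\subsection{Complexity}

\begin{definition}
A witness for $s\in X$ is a Hodge endomorphism $\alpha\in\End(L)$ at $s$ which is either
\begin{enumerate}
\item[(i)] skew-adjoint and non-zero, or
\item[(ii)] self-adjoint, with two different eigenvalues of multiplicity at least $3$.
\end{enumerate}
The complexity $\Delta(s)$ is the least value of $\|\alpha\|=|\tr\,\alpha^2|^{1/2}$ over all witnesses.
\end{definition}

A witness of type (ii) is also self-adjoint for the Hodge inner product, so it is diagonalisable. It can exist only if $n\ge4$. In both cases
\begin{equation}\label{eq:eigen}
\text{every eigenspace of $\alpha$ in $L_\CC$ has dimension at most $n$.}
\end{equation}
Indeed, in case (i) the rank of $\alpha$ is at least $2$, and the eigenspaces for non-zero eigenvalues are totally isotropic.

\begin{theorem}[Masser and W\"ustholz \cite{MW}]\label{thm:MW}
Let $A$ be a polarised abelian variety over a number field of degree $D$, with stable Faltings height $h_F(A)$. Then $\End(A_{\Qbar})\otimes\QQ$ is spanned by endomorphisms of Rosati norm at most $c\max\{D,h_F(A)\}^\kappa$. The constants depend only on $\dim A$ and the degree of the polarisation.
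\end{theorem}

This is their discriminant estimate combined with Minkowski's Second Theorem; see also \cite{GR} for the dependence on $D$.

\begin{proposition}\label{prop:complexity}
Let $s\in X(\Qbar)$ and $B=\max\{[K(s):K],h_F(\cA_s)\}$. The discriminant of $\NS(s)$ is at most $cB^\kappa$. If $s\in X^{[2]}$, then $s$ has a witness and $\Delta(s)\le cB^\kappa$.
\end{proposition}

\begin{proof}
We apply $p_k$ to the endomorphisms of $\cA_s$ from Theorem \ref{thm:MW}. This shows that the space of Hodge classes in $\bigwedge^kL_\QQ$ is spanned by integral classes of norm at most $cB^\kappa$. The case $k=1$ gives the first claim.

Say $s\in X^{[2]}$. If $\operatorname{rank}\NS(s)\ge2$ or if $E$ is a CM field, then $\bigwedge^2L_\QQ$ contains a non-zero Hodge class. The case $k=2$ then provides the witness.

By \eqref{eq:codim2} we may now assume that $E\neq\QQ$ is totally real. Let $k=\dim_ET\ge3$ and let $T_\RR=\bigoplus_\sigma T_\sigma$ be the orthogonal decomposition according to the embeddings of $E$. By Theorem \ref{thm:zarhin}, each line $\bigwedge^kT_\sigma$ lies in the real span of the Hodge classes. For $\omega,\omega'\in\bigwedge^kL_\RR$ we define a self-adjoint endomorphism $\alpha_{\omega,\omega'}$ by
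\[
(\alpha_{\omega,\omega'}x,y)=(\iota_x\omega,\iota_y\omega')+(\iota_y\omega,\iota_x\omega'),
\]
where $\iota$ denotes contraction. This construction is bilinear, $G$-equivariant and defined over $\QQ$. If $\omega$ generates $\bigwedge^kT_\sigma$, then $\alpha_{\omega,\omega}$ is a non-zero multiple of the projection onto $T_\sigma$, so it is not scalar on $T_\RR$.

By bilinearity, there are $\omega,\omega'$ in our spanning set for which the Hodge endomorphism $\alpha_{\omega,\omega'}$ is not scalar on $T$. It acts there by an element of $E\ssm\QQ$, so it has two eigenvalues of multiplicity at least $k$. A fixed multiple of it is integral and is the required witness.
\end{proof}

\section{Degenerating abelian schemes}\label{sec:degen}

In Sections \ref{sec:degen}--\ref{sec:height} we leave the orthogonal setting. Let $\Cbar$ be a smooth projective curve over a number field $K$, let $C\subseteq\Cbar$ be open and non-empty, and let $P\in\Cbar(K)\ssm C(K)$. Let $\cA\to C$ be a polarised abelian scheme of relative dimension $g$. We assume the following.
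\begin{enumerate}
\item[(A)] The scheme $\cA$ extends to a semi-abelian scheme $\cG$ over a proper flat model $\mathfrak C$ of $\Cbar$ over the integers of $K$.
\item[(B)] There is an $\ell_0$ such that, for distinct primes $\ell,\ell'\ge\ell_0$, the monodromy group of $\cA$ modulo $\ell\ell'$ is the product of the monodromy groups modulo $\ell$ and modulo $\ell'$.
\end{enumerate}
By Gabber's Lemma \cite{Gabber}, (A) always holds after enlarging $K$ and passing to a finite cover of $C$. We take $\ell_0$ larger than the degree of the polarisation.

Fix a non-constant $x\in K(C)$ whose only pole is $P$. For $s\in C(\Qbar)$ we put
\[
h(s)=1+h(x(s))\qquad\text{and}\qquad D(s)=[K(s):K].
\]
Any Weil height on $\Cbar$ is at most $ch(s)$ at $s$.

\subsection{Monodromy and Hodge forms}
An \emph{$M$-constant} is a family of real numbers $A_v\ge1$, indexed by the places of a number field $F$, with almost all $A_v$ equal to $1$. Its height is $[F:\QQ]^{-1}\sum_v[F_v:\QQ_v]\log A_v$. We also regard it as a function on the places of $\Qbar$. Each such place comes with an embedding of $\Qbar$ into a complete algebraically closed field $\CC_v$.

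We fix an $M$-constant $\rho$ over $K$ such that the sets
\[
U_v=\{u\in\Cbar(\CC_v);\ |x(u)|_v>\rho_v\}
\]
have the following properties. The closure of $U_v$ contains no point of $\Cbar\ssm C$ except $P$. If $v$ is infinite, then $U_v$ is a disc about $P$. If $v$ is finite, then all points of $U_v$ have the same reduction in $\mathfrak C$ as $P$. This is possible because $U_v$ shrinks to $P$ as $\rho_v$ grows, and because $x$ spreads out to all but finitely many fibres of $\mathfrak C$.

If $v$ is infinite and $u\in U_v\ssm\{P\}$, the local monodromy on $H_1(\cA_u,\ZZ)$ is $1+N_u$ with $N_u^2=0$. For $s\in C(\CC)$, let $\cN_s\subseteq\End\,H_1(\cA_s,\ZZ)$ be the set of all transports of these $N_u$ along paths to $s$. It is a single conjugacy class under the monodromy group.

We cover $C(\CC)$ by finitely many simply connected sets $\Omega$. Each is either a relatively compact coordinate disc or a small sector at a point of $\Cbar\ssm C$. We trivialise the homology over each $\Omega$.

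\begin{lemma}\label{lem:norms}
\begin{enumerate}
\item[(i)] The Hodge norm of $N_u$ is bounded independently of $v$ and $u$.
\item[(ii)] If $s\in\Omega$ is algebraic, then the Hodge norm at $s$ and a fixed norm agree up to a factor $c(D(s)h(s))^\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Schmid's norm estimates \cite[\S6]{Schmid}. A flat section that is invariant under the local monodromy has bounded norm, and this gives (i). On a sector with algebraic local coordinate $t$, any flat section of the local system or of its dual has norm $O(|\log|t||^\kappa)$. Since $|\log|t(s)||\le[K(s):\QQ]\,h(t(s))$, part (ii) follows.
\end{proof}

By a \emph{Hodge form of degree $k\ge1$} at $s\in C(\Qbar)$ we mean a $k$-linear map
\[
\theta:\big(\End\,H_1(\cA_s,\ZZ)\big)^k\to\ZZ
\]
that is a Hodge tensor. We abbreviate $\theta(N)=\theta(N,\ldots,N)$. We may also evaluate $\theta$ on endomorphisms of a Tate module of $\cA_s$, and modulo $m$ on endomorphisms of $\cA_s[m]$.

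Hodge tensors on abelian varieties are absolute Hodge, by Deligne's Theorem \cite{Deligne}. So each embedding $\sigma:\Qbar\to\CC$ gives a Hodge form $\theta^\sigma$ on the conjugate abelian variety, compatible with $\theta$ on torsion points. The squared Hodge norm of a Hodge tensor is its self-pairing under the polarisation, hence $\|\theta^\sigma\|=\|\theta\|$.

The absolute Galois group of $K(s)$ acts on the lattice of Hodge forms of degree $k$ through a finite group. By Minkowski's bound, its order is bounded in terms of $g$ and $k$. Thus $\theta$ is Galois invariant over an extension of $K(s)$ of bounded degree.

\subsection{Cusps}
Let $m\ge2$. Let $C_m$ be a connected component of the finite \'etale cover of $C_{\Qbar}$ that classifies isomorphisms $b:(\ZZ/m\ZZ)^{2g}\to\cA_u[m]$. It is Galois, and its group lies in $\mathrm{GL}_{2g}(\ZZ/m\ZZ)$. Let $\Cbar_m$ be its smooth completion. A \emph{cusp} is a point of $\Cbar_m$ above $P$. The function $x$ has a pole of the same order $r$ at every cusp.

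The stabiliser of a cusp $Q$ is generated by a matrix $1+N_Q$ with $N_Q^2=0$. This is an algebraic definition of $N_Q$ up to a unit of $\ZZ/m\ZZ$. For $\tilde s=(s,b)\in C_m(\Qbar)$ we put
\[
N(\tilde s,Q)=bN_Qb^{-1}\in\End(\cA_s[m]).
\]
By lifting paths, we see that every element of $\cN_s$ reduces modulo $m$ to $N(\tilde s,Q)$, up to a unit, for some cusp $Q$.

\begin{definition}\label{def:close}
Let $v$ be a place of $\Qbar$. We say that $\tilde s$ is $v$-close to $Q$ if it lies in the image of an analytic map $\varphi$ from a closed disc about $0$ in $\CC_v$ to $\Cbar_m(\CC_v)$ such that
\[
\varphi(0)=Q,\qquad x(\varphi(\tau))=\tau^{-r},\qquad |\tau|_v^{-r}>\rho_v\ \text{ on the disc}.
\]
\end{definition}

Suppose $v$ is given by $\sigma:\Qbar\to\CC$ and $\tilde s$ is $v$-close to $Q$. Then $\sigma(s)\in U_v$, and $\sigma(\tilde s)$ lies in the component of the preimage of $U_v$ that contains $\sigma(Q)$. So $\sigma$ carries $N(\tilde s,Q)$ to a unit multiple of $N_{\sigma(s)}$ modulo $m$. Hence
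\begin{equation}\label{eq:infinite}
\theta(N(\tilde s,Q))\equiv(\text{unit})\cdot\theta^\sigma(N_{\sigma(s)})\pmod m.
\end{equation}
At finite places we have a stronger conclusion.

\begin{lemma}\label{lem:finite}
Let $\theta$ be a Hodge form at $s$ and let $\ell\ge\ell_0$ be a prime divisor of $m$. If $\tilde s$ is $v$-close to $Q$ for a finite place $v$, then $\theta(N(\tilde s,Q))\equiv0\pmod\ell$.
\end{lemma}

\begin{proof}
Let $\mathfrak p\in\mathfrak C$ be the reduction of $P$ at $v$ and let $R$ be the completed local ring at $\mathfrak p$. The maximal torus of $\cG_{\mathfrak p}$ lifts uniquely to a formal subtorus of the formal completion of $\cG_R$; see \cite[II.1]{FC}. For $j\ge1$, its $j$-torsion is a closed subgroup scheme $M_j\subseteq\cG_R$ that is finite, flat and of multiplicative type. Each $u\in U_v$ gives a homomorphism $R\to\CC_v$ and so a subgroup $M_j(u)\subseteq\cG_u(\CC_v)$.

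The maximal torus of $\cG_P$ extends to a closed subtorus of $\cG$ over the closure of $P$, by \cite[I.2.9]{FC}. By uniqueness of lifts, its formal completion lies in our formal subtorus. Therefore $M_m(P)$ contains the $m$-torsion of the maximal torus of $\cG_P$.

We claim that the image of $N(\tilde s,Q)$ lies in $M_m(s)$. An element in the image of $N_Q$ defines an $m$-torsion section $\xi$ of $\cA$ over $C_m$. The image of the logarithm of the local monodromy lies in the homology of the maximal torus of $\cG_P$. So $\xi$ extends across $Q$ to a section of $\cG$ whose value at $Q$ lies in this torus. In particular $\xi(Q)\in M_m(P)$.

Let $\varphi$ be as in Definition \ref{def:close} and let $\mathcal T$ be the Tate algebra of its disc. The image of the disc in $\Cbar$ lies in $U_v$. By the maximum principle, the maximal ideal at $\mathfrak p$ pulls back to topologically nilpotent elements of $\mathcal T$. So we obtain a homomorphism $R\to\mathcal T$. Over $\mathcal T$, the group scheme $\cG[m]$ is \'etale and separated, and $M_m$ is finite \'etale. Hence $M_m$ is open and closed in $\cG[m]$. The section $\xi\circ\varphi$ meets $M_m$ at the centre, and $\operatorname{Spec}\mathcal T$ is connected. So $\xi(\tilde s)\in M_m(s)$, which proves the claim.

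Let $\Lambda$ be the $\ell$-adic Tate module of $\cA_s$. Its Weil pairing is perfect since $\ell\ge\ell_0$. The groups $M_{\ell^j}(s)$ define a direct summand $\Lambda_0\subseteq\Lambda$. An open subgroup of the decomposition group at $v$ acts on $\Lambda_0$ by the cyclotomic character, and hence trivially on $\Lambda/\Lambda_0^\perp$. This holds whether or not $v$ divides $\ell$. The same subgroup acts by the cyclotomic character on
\[
W=\mathrm{Hom}(\Lambda/\Lambda_0^\perp,\Lambda_0)\subseteq\End(\Lambda).
\]
This character has infinite order, whereas $\theta$ is invariant under an open subgroup. So $\theta$ vanishes on $W^k$.

Modulo $\ell$, the map $N(\tilde s,Q)$ has image in $\Lambda_0/\ell\Lambda_0$. It is skew-adjoint for the Weil pairing, so it kills $\Lambda_0^\perp$. It therefore lies in $W/\ell W$, and the lemma follows.
\end{proof}

\section{Runge's method}\label{sec:runge}

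We require Runge's method with a polynomial dependence on the level. In this section we call a quantity \emph{moderate} if it is at most $m^\kappa$. An $M$-constant is moderate if its height is. A polynomial is moderate if its degree and the affine height of its coefficients are.

\begin{proposition}\label{prop:runge}
Let $m\ge2$, let $\tilde s\in C_m(\Qbar)$ lie above $s$, and let $Q$ be a cusp. If there is no place $v$ for which $\tilde s$ is $v$-close to $Q$, then $h(s)\le m^\kappa$.
\end{proposition}

We first find a plane model.

\begin{lemma}\label{lem:model}
There is a function $y$ with $\Qbar(C_m)=\Qbar(x,y)$ whose minimal polynomial over $\Qbar(x)$ is $\Phi(x,Y)$, where $\Phi\in\Qbar[X,Y]$ is moderate and monic in $Y$.
\end{lemma}

\begin{proof}
The degree of $x$ on $\Cbar_m$ is moderate. Fix a projective embedding of $\cA$ over $C$ by a symmetric line bundle. By the theorem of Silverman and Tate \cite[Theorem A]{Silverman}, every torsion point of $\cA_u$ has height at most $ch(u)$. Letting $h(u)$ tend to infinity, we see that the $2g$ tautological sections define maps of moderate degree from $\Cbar_m$ to projective space.

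For each of these sections we divide its coordinates by one that does not vanish identically. Together with fixed generators of $K(C)$, the resulting functions generate $\Qbar(C_m)$, and their number is independent of $m$. Some linear combination $y_0$ of them, with moderate integer coefficients, is a primitive element over $\Qbar(x)$. It has moderate degree. Moreover
\[
h(y_0(\tilde u))\le c\big(h(x(\tilde u))+\log m\big)
\]
for all $\tilde u\in\Cbar_m(\Qbar)$, with a moderate number of exceptions.

The irreducible polynomial $\Phi_0$ relating $x$ and $y_0$ has moderate degree $\delta$. By giving $x$ moderate integer values we find $\delta^2+1$ zeros of $\Phi_0$ of moderate height. By B\'ezout's Theorem, these zeros determine $\Phi_0$ up to a scalar among the polynomials of degree at most $\delta$. So Cramer's Rule allows us to take $\Phi_0$ moderate. Finally we let $y$ be $y_0$ times the leading coefficient of $\Phi_0(x,Y)$.
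\end{proof}

We also use a quantitative form of Eisenstein's Theorem, see \cite{BB}. Suppose $\Psi\in\Qbar[\tau,Y]$ is separable in $Y$, with degree and height at most $B\ge2$. If the power series $\sum_{j\ge0}a_j\tau^j$ is a root of $\Psi$, then $|a_j|_v\le A_v^{j+1}$ for an $M$-constant $A$ whose height is at most an absolute power of $B$.

\begin{proof}[Proof of Proposition \ref{prop:runge}]
Let $t$ be the number of cusps, so that $\deg_Y\Phi=rt$. At each cusp $Q'$ we choose a formal parameter $\tau$ with $x=\tau^{-r}$ and expand $y$ as a Laurent series $y_{Q'}(\tau)$. The pole orders of these series are at most a moderate $j_0$. The roots of $\Phi(\tau^{-r},Y)$ are the $rt$ series $y_{Q'}(\zeta\tau)$ with $\zeta^r=1$.

We apply Eisenstein's Theorem to each $\tau^{j_0}y_{Q'}(\tau)$. It shows that the coefficients of moderate index have moderate height. It also gives a moderate $M$-constant $A$ such that all $y_{Q'}$ converge for $0<|\tau|_v<A_v^{-1}$. We enlarge $A$, keeping it moderate, so that $A_v\ge\rho_v$ and so that $|a|_v\le A_v$ for every root $a$ of the discriminant of $\Phi$ with respect to $Y$.

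For $0<|\tau|_v<A_v^{-1}$, the point $(\tau^{-r},y_{Q'}(\tau))$ is then a smooth point of the plane curve $\Phi=0$. We obtain analytic maps
\[
\varphi_{Q'}:\{\tau\in\CC_v;\ |\tau|_v<A_v^{-1}\}\to\Cbar_m(\CC_v),\qquad\varphi_{Q'}(0)=Q'.
\]
Their images cover the set where $|x|_v>A_v^r$. By hypothesis $\tilde s$ is never in the image of $\varphi_Q$.

Next we construct a non-zero function $f=F(x,y)$ that vanishes at every cusp other than $Q$. We take $\deg_XF\le J$ and $\deg_YF<rt$, where $J=t(rtj_0+1)$. There are $rt(J+1)$ unknown coefficients. The pole of $f$ at a cusp has order at most $rJ+rtj_0$. So the number of linear conditions is at most
\[
(t-1)(rJ+rtj_0+1)<rt(J+1).
\]
This linear system has moderate size and its entries have moderate height. By Cramer's Rule it has a moderate solution $F\neq0$. We have $f\ne0$ because $\deg_YF<\deg_Y\Phi$.

If $f(\tilde s)=0$, then $x(s)$ is a root of the resultant of $F$ and $\Phi$ with respect to $Y$. This is a non-zero moderate polynomial, so $h(s)$ is moderate. We now assume $f(\tilde s)\ne0$.

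Since $\Phi$ is monic in $Y$, there are a moderate $d$ and a moderate $M$-constant $B$ such that $|f|_v\le B_v\max\{1,|x|_v\}^d$ away from the cusps. We claim that
\begin{equation}\label{eq:runge}
|f(\tilde s)|_v\le B_vA_v^{rd+1}\max\{1,|x(s)|_v\}^{-1/r}
\end{equation}
for all $v$. This is clear if $|x(s)|_v\le A_v^r$. Otherwise $\tilde s=\varphi_{Q'}(\tau)$ with $Q'\ne Q$ and $|\tau|_v=|x(s)|_v^{-1/r}$. The function $f\circ\varphi_{Q'}$ is analytic on the whole disc and vanishes at $0$. By the maximum principle it is bounded by $B_vA_v^{rd}$. So \eqref{eq:runge} follows from Schwarz's Lemma.

We apply the product formula to $f(\tilde s)$. By \eqref{eq:runge}, the quantity $h(x(s))/r$ is at most the height of the moderate $M$-constant $BA^{rd+1}$.
\end{proof}

\section{A height bound}\label{sec:height}

\begin{theorem}\label{thm:height}
Assume (A) and (B), and fix $k\ge1$. Let $s\in C(\Qbar)$ and let $\theta$ be a Hodge form of degree $k$ at $s$. Suppose that
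\begin{enumerate}
\item[(a)] $\theta(N)\neq0$ for some $N\in\cN_s$, and
\item[(b)] for every prime $\ell\ge\ell_0$ there is an $N\in\cN_s$ with $\theta(N)\equiv0\pmod\ell$.
\end{enumerate}
Then
\[
h(s)\le c\big(D(s)\log(2+\|\theta\|)\big)^\kappa,
\]
where $c$ and $\kappa$ are independent of $s$ and $\theta$.
\end{theorem}

\begin{proof}
We abbreviate $D=D(s)$, $h=h(s)$ and $\Theta=2+\|\theta\|$. We will twice use Chebyshev's estimate: for an integer $a\neq0$, there is a prime $\ell\ge\ell_0$ with $\ell\nmid a$ and $\ell\le c\log(2|a|)$.

Consider the embeddings $\sigma:\Qbar\to\CC$ for which $\sigma(s)$ lies in the corresponding disc $U_v$. For these we put $a_\sigma=\theta^\sigma(N_{\sigma(s)})\in\ZZ$. This integer depends only on the restriction of $\sigma$ to an extension of $K(s)$ of bounded degree. So it takes at most $cD$ values. By Lemma \ref{lem:norms}(i) we have $|a_\sigma|\le c\Theta$. Hence there is a prime $\ell$ with
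\[
\ell_0\le\ell\le cD\log\Theta
\]
that divides no non-zero $a_\sigma$.

Over each set $\Omega$, the set $\cN_s$ does not depend on $s$. We fix finitely many of its elements whose $k$-th tensor powers span the same space as all the $N^{\otimes k}$ with $N\in\cN_s$. By (a), one of these elements $N'$ has $\theta(N')\ne0$. Lemma \ref{lem:norms}(ii) gives $|\theta(N')|\le c\Theta(Dh)^\kappa$. So there is a prime $\ell'\nmid\ell\,\theta(N')$ with
\[
\ell_0\le\ell'\le c\log(\Theta Dh).
\]

By (b) and (B) there is an $N\in\cN_s$ such that $\theta(N)$ is divisible by $\ell$ but not by $\ell'$. We put $m=\ell\ell'$ and fix $\tilde s\in C_m(\Qbar)$ above $s$. There is then a cusp $Q$ with
\begin{equation}\label{eq:cusp}
\theta(N(\tilde s,Q))\equiv0\pmod\ell\qquad\text{and}\qquad\theta(N(\tilde s,Q))\not\equiv0\pmod{\ell'}.
\end{equation}

Suppose $\tilde s$ is $v$-close to $Q$. If $v$ is finite, then Lemma \ref{lem:finite} applied to $\ell'$ contradicts \eqref{eq:cusp}. If $v$ is infinite, then \eqref{eq:infinite} and \eqref{eq:cusp} show that some $a_\sigma$ is non-zero and divisible by $\ell$. This contradicts the choice of $\ell$.

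So Proposition \ref{prop:runge} applies and yields
\[
h\le(\ell\ell')^\kappa\le c\big(D\log\Theta\cdot\log(\Theta Dh)\big)^\kappa.
\]
The power of $\log h$ on the right can be absorbed on the left, and the theorem follows.
\end{proof}

\section{Large Galois orbits}\label{sec:LGO}

We return to a curve $V\subseteq X$ as in Theorem \ref{thm:main}. Let $C\to V$ be a finite surjective morphism from a smooth curve, and pull back the Kuga-Satake scheme to $C$. We may assume (A), and that the Zariski closure of the monodromy group $\Gamma_0$ is connected.

\subsection{The monodromy}
Since $V$ is not complete, there is a point $P\in\Cbar\ssm C$. We enlarge $K$ so that everything is defined over it. The local monodromy $1+N_0$ at $P$ is non-trivial. Otherwise the period map to the bounded domain $\cD$ would extend across $P$, which is impossible as $C\to X$ is proper.

The curve $V$ is Hodge generic. So by Andr\'e's Theorem \cite[Theorem 1]{AndreMT}, the Zariski closure of $\Gamma_0$ is a normal subgroup of $\Spin(L)$. It is non-trivial and $n\ge3$, so it is all of $\Spin(L)$. By strong approximation \cite{MVW,Nori}, the group $\Gamma_0$ surjects onto $\Spin(L)(\ZZ/m\ZZ)$ for all $m$ prime to a fixed integer. In particular (B) holds.

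We view $N_0$ as an element of $\bigwedge^2L_\QQ$ inside the Clifford algebra. The components of $N_0^2$ in degrees $4$ and $0$ are non-zero multiples of $N_0\wedge N_0$ and of $(N_0,N_0)$, and both vanish. So $N_0$ is decomposable and the corresponding plane is degenerate. Thus
\[
p_2(N_0)=e_0\wedge w_0,\qquad q(e_0)=(e_0,w_0)=0,
\]
with linearly independent $e_0,w_0\in L_\QQ$. We put $q_0=q(w_0)$. The square of $e_0\wedge w_0$ is the map $x\mapsto-q_0(e_0,x)e_0$, so $P$ is of type III exactly when $q_0\ne0$.

We increase $\ell_0$ so that, for $\ell\ge\ell_0$, the prime $\ell$ is odd, the space $L/\ell L$ is non-degenerate, and $e_0,w_0$ have linearly independent reductions. Let $\FF$ be $\CC$ or $\FF_\ell$ with $\ell\ge\ell_0$. An \emph{admissible pair} over $\FF$ is a pair of linearly independent vectors $e,w\in L\otimes\FF$ with
\[
q(e)=(e,w)=0\qquad\text{and}\qquad q(w)=q_0.
\]

\begin{lemma}\label{lem:witt}
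If $(e,w)$ is an admissible pair over $\FF$, then some element of $\Spin(L)(\FF)$ maps $e_0\wedge w_0$ to a non-zero multiple of $e\wedge w$.
\end{lemma}

\begin{proof}
By Witt's Theorem there is an isometry that maps $(e_0,w_0)$ to $(e,w)$. It remains to correct its determinant and spinor norm.

The orthogonal complement of $e_0$ and $w_0$ has dimension $n>(n+2)/2$, so it contains an anisotropic vector. The reflection in this vector fixes $e_0$ and $w_0$ and corrects the determinant. Next choose an isotropic $e_0'$ with $(e_0,e_0')=1$ and $(w_0,e_0')=0$. For $a\in\FF^\times$, consider the isometry that multiplies $e_0$ by $a$, multiplies $e_0'$ by $a^{-1}$, and fixes their orthogonal complement. It has determinant $1$ and spinor norm $a$, and it multiplies $e_0\wedge w_0$ by $a$.
\end{proof}

For $\alpha\in\End(L)$ and $\nu=e\wedge w$, a direct computation gives
\begin{equation}\label{eq:traces}
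\begin{aligned}
\tr(\alpha\nu)&=2(\alpha e,w)&&\text{if $\alpha$ is skew-adjoint},\\
\tr(\alpha\nu\alpha\nu)&=2(\alpha e,w)^2-2(\alpha e,e)(\alpha w,w)&&\text{if $\alpha$ is self-adjoint}.
\end{aligned}
\end{equation}
The next two lemmas will supply hypotheses (a) and (b) of Theorem \ref{thm:height}.

\begin{lemma}\label{lem:nonzero}
If $\alpha$ is a witness, then the relevant expression in \eqref{eq:traces} is non-zero for some admissible pair over $\CC$.
\end{lemma}

\begin{proof}
Say $\alpha$ is skew-adjoint. The isotropic cone is irreducible and spans $L_\CC$, so there is an isotropic $e\neq0$ that is not an eigenvector of $\alpha$. Then $(\alpha e,\cdot)$ is a non-zero linear form on $e^\perp/\CC e$. This space is non-degenerate of dimension $n\ge3$, so it is spanned by its non-zero vectors $w$ with $q(w)=q_0$. One of them has $(\alpha e,w)\ne0$.

Say $\alpha$ is self-adjoint, with eigenvalues $a\ne b$ of multiplicity at least $3$. Choose orthonormal eigenvectors $x_1,x_3$ for $a$ and $x_2,x_4$ for $b$. We take $e=x_1+\sqrt{-1}\,x_2$ and $w=t_3x_3+t_4x_4$, where $t_3^2+t_4^2=q_0$ and $at_3^2+bt_4^2\neq0$. Then $(\alpha e,w)=0$ and $(\alpha e,e)(\alpha w,w)\ne0$.
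\end{proof}

\begin{lemma}\label{lem:zero}
If $\alpha$ is a witness and $\ell\ge\ell_0$, then there is an admissible pair over $\FF_\ell$ with $(\alpha e,e)=(\alpha e,w)=0$.
\end{lemma}

\begin{proof}
Since $n+2\ge5$, the Chevalley-Warning Theorem gives $e\ne0$ with $q(e)=(\alpha e,e)=0$. Let $u$ be the image of $\alpha e$ in the non-degenerate $n$-dimensional space $e^\perp/\FF_\ell e$. We need a non-zero $w\in u^\perp$ with $q(w)=q_0$. Recall that a quadratic form over $\FF_\ell$ of rank at least $2$ represents all non-zero elements, and that one in at least $3$ variables has a non-trivial zero.

If $n\ge4$, then $u^\perp$ has dimension at least $3$ and rank at least $2$, so we are done.

If $n=3$, then $\alpha$ is skew-adjoint and we are free to take any isotropic $e\ne0$. There is no difficulty if $u=0$. If $q_0=0$ in $\FF_\ell$, we use Chevalley-Warning to arrange $q(\alpha e)=0$. Then either $u=0$ or we can take $w=u$.

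If $q_0\neq0$ in $\FF_\ell$, it is enough to have $q(\alpha e)\ne0$, since $u^\perp$ then has rank $2$. Suppose instead that $q\circ\alpha$ vanishes at all isotropic vectors. Then it is a multiple of $q$. But $\alpha$ is singular, being skew-adjoint in dimension $5$, so $q\circ\alpha=0$. Hence the image of $\alpha$ is totally isotropic and its kernel has dimension at least $3$. We take for $e$ an isotropic vector in the kernel, and then $u=0$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem \ref{thm:LGO}]
Degrees and heights on $C$ and on $V$ are comparable, so we may work with a point $s\in C$. The points in question are algebraic, because special subvarieties are defined over $\Qbar$ and no proper one contains $V$. We have $h_F(\cA_s)\le ch(s)$ by \cite[V.4]{FC}. So the bounds in Proposition \ref{prop:complexity} are at most $c(D(s)h(s))^\kappa$.

Say $s$ lies above $X^{[2]}$, and let $\alpha$ be a witness of least norm. We define
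\[
\theta(Y)=\tr(\alpha\,p_2(Y))\qquad\text{or}\qquad\theta(Y_1,Y_2)=\tr(\alpha\,p_2(Y_1)\,\alpha\,p_2(Y_2)),
\]
according as $\alpha$ is skew-adjoint or self-adjoint. This is a Hodge form at $s$ of degree $1$ or $2$, and $\|\theta\|\le c(D(s)h(s))^\kappa$.

By Lemmas \ref{lem:witt} and \ref{lem:nonzero}, the polynomial $\gamma\mapsto\theta(\gamma N_0\gamma^{-1})$ is not identically zero on $\Spin(L)$. As $\Gamma_0$ is Zariski dense, hypothesis (a) of Theorem \ref{thm:height} holds. By Lemmas \ref{lem:witt} and \ref{lem:zero} and by \eqref{eq:traces}, the same polynomial has a zero in $\Spin(L)(\FF_\ell)$ for every $\ell\ge\ell_0$. Strong approximation lifts this zero to $\Gamma_0$, so (b) holds too. We conclude that
\[
h(s)\le c\big(D(s)\log(2D(s)h(s))\big)^\kappa,
\]
and hence $h(s)\le cD(s)^\kappa$. Proposition \ref{prop:complexity} now gives the same bound for $\Delta(s)$ and for the discriminant of $\NS(s)$. This proves (i).

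For (ii) we choose $P$ of type III, so that $q_0\ne0$. It remains to treat points with $\NS(s)=\ZZ\xi$ for some $\xi\neq0$. Here we take
\[
\theta(Y_1,Y_2)=(p_2(Y_1)\xi,\,p_2(Y_2)\xi).
\]
Again $\|\theta\|\le c\,q(\xi)\le c(D(s)h(s))^\kappa$. For an admissible pair we have
\[
q\big((e\wedge w)\xi\big)=q_0(e,\xi)^2.
\]
Every isotropic $e\neq0$ belongs to an admissible pair. Over $\CC$ some such $e$ has $(e,\xi)\ne0$. Over $\FF_\ell$ some such $e$ has $(e,\xi)=0$, by Chevalley-Warning. So (a) and (b) hold, and we conclude as before.
\end{proof}

\section{Unlikely intersections in orthogonal Shimura varieties}\label{sec:unlikely}

We finish with the strategy of Pila and Zannier, using the following counting theorem.

\begin{theorem}[Habegger and Pila {\cite[Corollary 7.2]{HP}}]\label{thm:count}
Let $Z\subseteq\RR^a\times\RR^b$ be definable and let $\epsilon>0$. There is a constant $c(Z,\epsilon)$ with the following property. Let $B\ge1$. Suppose there are more than $c(Z,\epsilon)B^\epsilon$ points $u\in\RR^b$ such that $(\alpha,u)\in Z$ for some $\alpha\in\ZZ^a$ with entries at most $B$ in absolute value. Then $Z$ contains a continuous path $t\mapsto(\alpha(t),u(t))$ with $\alpha$ semi-algebraic and $u$ non-constant.
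\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We keep the notation of Section \ref{sec:LGO}. Let $\Sigma\subseteq C(\Qbar)$ be the preimage of $X^{[2]}$. It is stable under $\mathrm{Gal}(\Qbar/K)$, because conjugates of special subvarieties are special. By Theorem \ref{thm:LGO}(i) and Northcott's Theorem, it suffices to bound $D(s)$ for $s\in\Sigma$.

On each set $\Omega$ from Section \ref{sec:degen} we have a holomorphic period map $z:\Omega\to\cD$. It is definable; on a sector this follows from the Nilpotent Orbit Theorem \cite{Schmid}. Let $S\subseteq\End(L_\CC)$ be the constructible set of all $\alpha$ that satisfy \eqref{eq:eigen}. Then
\[
Z=\{(\alpha,u)\in\End(L_\RR)\times\Omega;\ \alpha\in S\text{ and }\alpha z(u)\subseteq z(u)\}
\]
is definable.

Let $s\in\Sigma$ and $D=D(s)$. One of the sets $\Omega$ contains at least $D/c$ conjugates of $s$ over $K$. By Theorem \ref{thm:LGO}(i), each of these conjugates $u$ has height at most $cD^\kappa$ and has a witness $\alpha$ of Hodge norm at most $cD^\kappa$. We have $(\alpha,u)\in Z$. By Lemma \ref{lem:norms}(ii), the entries of $\alpha$ in a fixed basis are at most $B=cD^\kappa$. We now fix this $\kappa$ and apply Theorem \ref{thm:count} with $\epsilon=1/(2\kappa)$. If $D$ is large enough, we obtain a path $(\alpha(t),u(t))$ in $Z$ with $\alpha$ semi-algebraic and $u$ non-constant.

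The Zariski closure $S'$ of the path $\alpha$ in $S$ has dimension at most $1$. Since $n\ge3$, no $n$-dimensional subspace of $L_\CC$ is totally isotropic. So the isotropic eigenlines of an element of $S$ form a set of dimension at most $n-2$. Hence the isotropic eigenlines of all elements of $S'$ lie in a Zariski closed set $Y\subsetneq\check\cD$ of dimension at most $n-1$.

We have $z(u)\in Y$ for uncountably many $u\in\Omega$. By analytic continuation, $Y$ contains the image in $\cD$ of the universal cover of $C(\CC)$. This image is stable under $\Gamma_0$. But $\Gamma_0$ is Zariski dense in $\Spin(L)$, which acts transitively on $\check\cD$. So $Y=\check\cD$, a contradiction. Therefore $D$ is bounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:K3}]
Let $L$ be the transcendental lattice of the very general fibre, with the sign of its form reversed. It has signature $(n,2)$ with $n=20-\rho\ge3$. After a finite base change, the family has a period map to a Shimura variety $X$ of neat level for $L$. This map is defined over $\Qbar$, see \cite{AndreK3,MPK3}. It is non-constant because the monodromy is infinite.

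Let $V$ be the closure of its image. By Theorem \ref{thm:zarhin} and the hypothesis on endomorphisms, $V$ lies in no proper special subvariety. If $V$ were complete, the period map would extend across all punctures and every local monodromy would be finite. So $V$ is not complete.

By \eqref{eq:codim2}, a fibre maps to $X^{[2]}$ exactly when it has Picard number at least $\rho+2$ or has real or complex multiplication. Theorem \ref{thm:main} shows that there are only finitely many such fibres.
\end{proof}

\end{document}
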